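\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{Sharp bounds in the discretised $ABC$ sum-product problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\HH}{\mathsf{H}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
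\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Let $0<\kappa\le\beta\le\alpha<1$ and $0<\gamma\le1$. Suppose that $A,B\subset[0,1]$ and $C\subset[\frac12,1]$ are $\delta$-separated, that $|A|\le\delta^{-\alpha}$ and $|B|\ge\delta^{-\beta}$, and that $B,C$ satisfy Frostman conditions with exponents $\kappa,\gamma$. We determine the best exponent $\epsilon$ in the estimate $\max_{c\in C}|A+cB|_\delta\ge\delta^{-\epsilon+o(1)}|A|$. It is positive exactly when
\[ \gamma>\tfrac{(\alpha-\beta)(1-\kappa)}{1-\beta}. \]
We then drop all non-concentration hypotheses, and characterise the branching profiles of $A,B,C$ which force a power gain. The method also gives a Szemer\'edi--Trotter theorem for $\delta$-tubes which is valid, and sharp, for every pair of branching profiles.
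\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Take three finite sets $A,B,C\subset\R$. By how much does the largest of the sums $A+cB$, $c\in C$, exceed $A$? As soon as $|C|$ is larger than an absolute constant, the Szemer\'edi--Trotter theorem \cite{ST} gives
\[ \max_{c\in C}|A+cB|\gtrsim\min\big\{|A||B|,(|A||B||C|)^{1/2}\big\}. \]
This paper concerns the $\delta$-discretised form of the question. There $|A+cB|$ is replaced by $|A+cB|_\delta$, the number of dyadic intervals of length $\delta\in2^{-\N}$ which meet $A+cB$. The answer now depends on the behaviour of the sets at all scales between $\delta$ and $1$.

A \emph{$\delta$-set} is a non-empty subset of $\delta\Z\cap[0,1]$. A probability measure $\nu$ is \emph{$(\delta,s,K)$-Frostman} if $\nu(B(x,r))\le Kr^s$ for all $x\in\R$ and $r\ge\delta$. A finite set is $(\delta,s,K)$-Frostman if its normalised counting measure is. We write $\pi_c(p):=p_1+cp_2$ for $p\in\R^2$. Extending Bourgain's theorem \cite{Bo}, which is the case $\alpha=\beta$ (see also He \cite{He}), Orponen \cite{O} proved the following result, which we state in an equivalent form.

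\begin{thm}[Orponen]\label{t:O}
Let $0<\beta\le\alpha<1$, $\kappa>0$ and $(\alpha-\beta)/(1-\beta)<\gamma\le1$. There is $\epsilon>0$ with the following property for all small $\delta$. If $A,B$ are $\delta$-sets with $|A|\le\delta^{-\alpha}$ and $|B|\ge\delta^{-\beta}$, if $B$ is $(\delta,\kappa,\delta^{-\epsilon})$-Frostman, and if $\nu$ is a $(\delta,\gamma,\delta^{-\epsilon})$-Frostman measure on $[\frac12,1]$, then some $c\in\spt\nu$ satisfies $|\pi_c(G)|_\delta\ge\delta^{-\epsilon}|A|$ for all $G\subset A\times B$ with $|G|\ge\delta^\epsilon|A||B|$.
\end{thm}

He conjectured that $\gamma>\alpha-\beta$ is enough when $\kappa=\beta$. This was confirmed in \cite[Theorem 1.7]{OS}, where a solution by Eberhard and Varj\'u is also reported.

\begin{thm}[Orponen--Shmerkin]\label{t:OS}
Let $\alpha\in(0,1)$ and $\beta,\gamma\in(0,1]$ satisfy $\beta+\gamma>\alpha$. There is $\chi>0$ with the following property for all small $\delta$. If $A,B$ are $\delta$-sets, $|A|\le\delta^{-\alpha}$, $B$ is $(\delta,\beta,\delta^{-\chi})$-Frostman, and $C\subset\delta\Z\cap[1,2]$ is $(\delta,\gamma,\delta^{-\chi})$-Frostman, then some $c\in C$ satisfies $|\pi_c(G)|_\delta\ge\delta^{-\chi}|A|$ for all $G\subset A\times B$ with $|G|\ge\delta^\chi|A||B|$.
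\end{thm}

(In \cite{OS} it is assumed that $\beta\le\alpha$. If $\beta>\alpha$, apply that statement with $\alpha$ in place of $\beta$.) Neither theorem specifies the size of the gain. Our first result gives the optimal gain in Theorem \ref{t:O}, and with it the optimal range of $\gamma$. For $\alpha\in(0,1)$, $0<\kappa\le\beta<1$ and $\gamma\in(0,1]$, put
\[ \gamma_0:=\min\{\gamma,\kappa\},\qquad\gamma_1:=\min\{\gamma,1-\kappa\},\qquad L:=\frac{1-\beta}{1-\kappa}, \]
and
\begin{equation}\label{e:eps}
\epsilon_*:=\max\Big\{0,\ \beta-\alpha,\ \frac{\gamma_0}{\gamma_0+\gamma_1}\big(\gamma_1L-(\alpha-\beta)\big)\Big\}.
\end{equation}

\begin{thm}\label{main}
Let $\alpha\in(0,1)$, $0<\kappa\le\beta<1$ and $\gamma\in(0,1]$. Consider the following hypotheses on $\delta$-sets $A,B$ and a probability measure $\nu$ on $[\frac12,1]$:
\begin{enumerate}
\item[(A)] $|A|\le\delta^{-\alpha}$.
\item[(B)] $|B|\ge\delta^{-\beta}$, and $B$ is $(\delta,\kappa,\delta^{-\eta})$-Frostman.
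\item[(C)] $\nu$ is $(\delta,\gamma,\delta^{-\eta})$-Frostman.
\end{enumerate}
\textup{(i)} For every $\epsilon<\epsilon_*$ there are $\eta,\delta_0>0$ such that, if $\delta\le\delta_0$ and \textup{(A)--(C)} hold, then some $c\in\spt\nu$ satisfies
\[ |\pi_c(G)|_\delta\ge\delta^{-\epsilon}|A|\qquad\text{for all }G\subset A\times B\text{ with }|G|\ge\delta^\eta|A||B|. \]
\textup{(ii)} For every $\epsilon>\epsilon_*$ and $\eta>0$ there are arbitrarily small $\delta$, and $A,B,\nu$ satisfying \textup{(A)--(C)}, such that $|A+cB|_\delta<\delta^{-\epsilon}|A|$ for all $c\in\spt\nu$.
\end{thm}

\begin{remark}
Nothing is lost by assuming $\kappa\le\beta$, since the Frostman condition gives $|B|\ge\delta^{\eta-\kappa}$. For $\beta\le\alpha$,
\begin{equation}\label{e:threshold}
\epsilon_*>0\quad\Longleftrightarrow\quad\gamma>\frac{(\alpha-\beta)(1-\kappa)}{1-\beta}.
\end{equation}
The thresholds in Theorems \ref{t:O} and \ref{t:OS} are the endpoint cases $\kappa\to0$ and $\kappa=\beta$. If $\kappa<\beta<\alpha$, then \eqref{e:threshold} is a strictly larger range than the two theorems give together. For example, if $(\alpha,\beta,\kappa)=(\frac34,\frac12,\frac14)$, both of them need $\gamma>\frac12$. The true threshold is $\frac38$, and the optimal gain at $\gamma=\frac12$ is $\frac1{36}$.
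\end{remark}

Orponen \cite{O} also suggested that the non-concentration hypotheses on $B$ and $C$ in his conjecture could be weakened. Our second result removes them, and replaces them by a condition which is necessary and sufficient.

\begin{definition}
A \emph{profile} is a measurable function $\ba\colon[0,1]\to[0,1]$, extended by zero outside $[0,1]$. A $\delta$-set $A$ is \emph{$(\ba,\eta)$-uniform} if every dyadic interval $I$ of length $\delta^x\in[\delta,1]$ which meets $A$ satisfies
\[ \delta^{\eta-\int_x^1\ba}\le|A\cap I|\le\delta^{-\eta-\int_x^1\ba}. \]
For $s,t\in[0,1]$, let $s\odot t:=\min\{1,s+t\}$ if $st>0$, and $s\odot t:=0$ if $st=0$. For two profiles $\bb,\bc$, define
\[ (\bb\oplus\bc)(z):=\esssup_{0\le x\le z}\ \bb(x)\odot\bc(z-x),\qquad z\in[0,1]. \]
\end{definition}

Thus $\ba(x)$ is the dimension of $A$ at scale $\delta^x$. Uniformity is only a normalisation. By Lemma \ref{l:unif} and the Arzel\`a--Ascoli theorem, any sequence of $\delta$-sets with $\delta\to0$ becomes $(\ba,o(1))$-uniform for some profile $\ba$ after passing to a subsequence, and to subsets of relative size $\delta^{o(1)}$. Similarly, one may arrange that all elements of $C$ have size about $\delta^\sigma$. The main case $C\subset[\frac12,1]$ corresponds to $\sigma=0$.

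\begin{thm}\label{t:criterion}
Let $\sigma\in[0,1)$, and let $\ba,\bb,\bc$ be profiles with $\bc=0$ a.e.\ on $[0,\sigma]$. Call a triple of $\delta$-sets $A,B,C$ \emph{$\eta$-admissible} if they are $(\ba,\eta)$-, $(\bb,\eta)$- and $(\bc,\eta)$-uniform, respectively, and $C\subset[\delta^{\sigma+\eta},\delta^{\sigma-\eta}]$. Consider the condition
\begin{equation}\label{e:criterion}
\ba(z)\ge\max\{\bb(z-\sigma),(\bb\oplus\bc)(z)\}\qquad\text{for a.e. }z\in[0,1].
\end{equation}
\textup{(i)} If \eqref{e:criterion} fails, there are $\eta,\delta_0>0$ such that for every $\eta$-admissible triple with $\delta\le\delta_0$, some $c\in C$ satisfies
\begin{equation}\label{e:expansion}
|\pi_c(G)|_\delta\ge\delta^{-\eta}|A|\qquad\text{for all }G\subset A\times B\text{ with }|G|\ge\delta^\eta|A||B|.
\end{equation}
\textup{(ii)} If \eqref{e:criterion} holds, then for every $\eta>0$ there are $\eta$-admissible triples, with $\delta$ arbitrarily small, such that $|A+BC|_\delta\le\delta^{-\eta}|A|$.
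\end{thm}

For instance, we obtain the exact threshold when $C$, like $B$, is only assumed to be large and mildly non-concentrated.

\begin{cor}\label{c:sym}
Let $0<\kappa\le\beta<1$, $0<\lambda\le\gamma<1$ and
\[ \alpha<\alpha_*:=1-(1-\kappa-\lambda)_+\cdot\min\Big\{\frac{1-\beta}{1-\kappa},\frac{1-\gamma}{1-\lambda}\Big\}. \]
There is $\eta>0$ with the following property for all small $\delta$. Let $A,B$ and $C\subset[\frac12,1]$ be $\delta$-sets with $|A|\le\delta^{-\alpha}$, $|B|\ge\delta^{-\beta}$ and $|C|\ge\delta^{-\gamma}$. If $B$ is $(\delta,\kappa,\delta^{-\eta})$-Frostman and $C$ is $(\delta,\lambda,\delta^{-\eta})$-Frostman, then \eqref{e:expansion} holds for some $c\in C$. The statement is false for every $\alpha>\alpha_*$.
\end{cor}

Both theorems come from an argument about incidences which needs no product structure. Suppose that, in a finite system of points and lines, every line contains about $k\gg1$ points, and every point lies on about $r\gg1$ lines. The Szemer\'edi--Trotter theorem then says that there are $\gtrsim k\cdot kr$ points and $\gtrsim r\cdot kr$ lines. For $\delta$-tubes, the operation $\oplus$ gives the exact substitute for the factor $kr$.

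A \emph{configuration} is a non-empty set $\Omega$ of pairs $(p,\theta)\in(\delta\Z\cap[0,1])^2\times(\delta\Z\cap[0,1])$. A pair determines a point $p$ and a tube $T=\pi_\theta^{-1}(I)$, where $I$ is the dyadic $\delta$-interval containing $\pi_\theta(p)$. Let $P(\Omega)$ and $\mathcal T(\Omega)$ be the sets of these points and tubes. We call $\Omega$ \emph{$(\bw,\bc,\eta)$-uniform} if
\begin{itemize}
\item $\{p_2:(p,\theta)\in\Omega,\ p\in T\}$ is $(\bw,\eta)$-uniform for each $T=\pi_\theta^{-1}(I)\in\mathcal T(\Omega)$, and
\item $\{\theta:(p,\theta)\in\Omega\}$ is $(\bc,\eta)$-uniform for each $p\in P(\Omega)$.
\end{itemize}
Here and below, integrals without limits are over $[0,1]$.

\begin{thm}\label{t:inc}
Let $\bw,\bc$ be any profiles, and let $\epsilon>0$. There are $\eta,\delta_0>0$ such that every $(\bw,\bc,\eta)$-uniform configuration with $\delta\le\delta_0$ satisfies
\begin{equation}\label{e:inc}
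|P(\Omega)|\ge\delta^{\epsilon-\int\bw-\int\bw\oplus\bc}\qquad\text{and}\qquad|\mathcal T(\Omega)|\ge\delta^{\epsilon-\int\bc-\int\bw\oplus\bc}.
\end{equation}
Conversely, for every $\eta>0$ there are $(\bw,\bc,\eta)$-uniform configurations, with $\delta$ arbitrarily small, which satisfy the reverse inequalities with $-\eta$ in place of $\epsilon$.
\end{thm}

\begin{remark}
We do not determine the optimal gain for an arbitrary triple of profiles, or under the hypotheses of Corollary \ref{c:sym}. Proposition \ref{p:product} implies a lower bound for it, but we make no claim that this bound is always attained. Also, the proofs use compactness, and give no explicit values of $\eta$ and $\delta_0$.
\end{remark}

\subsection{Related work}
The result closest to Theorem \ref{t:criterion} is in Orponen's paper \cite{OKT}. It gives sufficient conditions for \eqref{e:expansion} when the sets satisfy Katz--Tao spacing conditions, and these are sharp under the stated hypotheses. The idea of applying Theorem \ref{t:OS} to pieces of $B$ and $C$ taken from different ranges of scales appears there.

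The sharp incidence bound for tubes under Frostman conditions is the Furstenberg set theorem of Ren and Wang \cite{RW}, which builds on \cite{OS}. Versions with other spacing hypotheses are due to Demeter and Wang \cite{DW}, Wang and Wu \cite{WW}, and Orponen and Shmerkin \cite{OSmild}, among others. These results impose a non-concentration condition on the whole family of points, or of tubes. Theorem \ref{t:inc} only takes the two local profiles as input, and they may be arbitrary. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} obtain stronger bounds for \emph{spread-out} sets of directions. That is a finer condition, which profiles do not detect.

\subsection{Comparison to known projection theorems}
Suppose that $\kappa=\beta\le\alpha$, and that $A$ is also Frostman with exponent $\alpha$. Then the theorem of Ren and Wang, applied to $A\times B$, gives the gain $\min\{\beta,(\beta+\gamma-\alpha)/2,1-\alpha\}$. This settles the Hausdorff dimension form of the problem. Theorem \ref{main} shows that the same gain holds with no condition on the distribution of $A$ if $\gamma\le\min\{\beta,1-\beta\}$, and it gives the exact loss for larger $\gamma$.

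The projection theorem in \cite{OSmild} only needs non-concentration at one scale, so it applies under (A)--(C). If $|A|=|B|=\delta^{-\beta}$, then $A\times B$ has at most a proportion of about $\delta^{\kappa(1-\beta)}$ of its points in any square of side $\delta^{1-\beta}$, and the resulting gain is $\frac12\gamma\kappa(1-\beta)$. In this case $\epsilon_*\ge\gamma\kappa(1-\beta)$, and $\epsilon_*=\frac12\gamma(1-\beta)/(1-\kappa)$ for small $\gamma$.

\subsection{Paper outline and proof sketch}
The only sum-product or incidence estimate that we use is Theorem \ref{t:OS}. In particular, we do not use \cite{RW}.

In Section \ref{s:prelim} we attach to a configuration a Lipschitz function $f(x,y,z)$, defined for $z\le x+y$. It counts the pairs $(p,\theta)$ up to errors $\delta^x$ along the tube, $\delta^y$ in the direction, and $\delta^z$ across the tube. This function, together with its submodularity and its behaviour under rescaling, comes from the work of Cohen, Pohoata and Zakharov \cite{CPZ}. We include proofs of what we need.

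In Section \ref{s:inc} we show that submodularity makes $f$ differentiable at almost every point of the boundary plane $z=x+y$. At such a point, a rescaled piece of the configuration is a dense subset of a product, and Theorem \ref{t:OS} gives
\[ \partial_zf\ge\partial_xf\odot\partial_yf. \]
(Finding a product inside a regular configuration, and then using the $ABC$ theorem, is the strategy of \cite{OS}.) Submodularity then lets us use, for each $z$ separately, the best splitting $z=x+y$. This proves \eqref{e:inc}.

Section \ref{s:examples} contains the matching examples, and an inequality of Mann type for $\oplus$. Section \ref{s:products} treats products. If $\bs$ is the profile of a typical projection of $A\times B$, and $\bw$ is that of a typical fibre, then $\bs\ge\bw\oplus\bc$ pointwise. Theorem \ref{t:criterion}(i) follows at once, and Theorem \ref{main}(i) reduces to an optimisation problem in one variable. Theorem \ref{main}(ii) is proved in Section \ref{s:sharp}.

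\section{Notation and preliminaries}\label{s:prelim}

\subsection{Scales and profiles}
We write $\delta=2^{-n}$, and logarithms are in base $2$. For $x\in[0,1]$, let $r_x:=2^{-\lfloor nx\rfloor}\sim\delta^x$, and let $[t]_x$ be the largest multiple of $r_x$ not exceeding $t$.

Most arguments concern a sequence of objects with $\delta\to0$. We suppress the index and pass to subsequences freely. The notation $U\lessapprox V$ means $U\le\delta^{-o(1)}V$ along the sequence, and $U\approx V$ means $U\lessapprox V\lessapprox U$.

Inequalities between profiles are meant almost everywhere. The operation $\odot$ is symmetric, and non-decreasing in each variable. The function $\bw\oplus\bc$ is measurable, being a pointwise limit of $L^q$-norms. Write $\T:=\{(x,y):x,y>0,\ x+y<1\}$. By Fubini's theorem,
\begin{equation}\label{e:fubini}
\bs\ge\bw\oplus\bc\quad\Longleftrightarrow\quad\bs(x+y)\ge\bw(x)\odot\bc(y)\text{ for a.e. }(x,y)\in\T.
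\end{equation}

\subsection{Uniform subsets}
We use a standard pigeonholing lemma.

\begin{lemma}\label{l:unif}
Let $\mathcal P_1,\dots,\mathcal P_m$ be partitions of a finite set $\Omega\ne\emptyset$, and put $K:=2m(1+\log|\Omega|)^m$. There are numbers $M_i$ and a subset $\Omega'\subset\Omega$ with $|\Omega'|\ge|\Omega|/K$ such that
\[ M_i/K\le|\Omega'\cap Q|\le|Q|<2M_i\qquad\text{for all }Q\in\mathcal P_i\text{ which meet }\Omega'. \]
\end{lemma}

\begin{proof}
By the pigeonhole principle, there are numbers $M_i$ and a set $\Omega_1\subset\Omega$ with $|\Omega_1|\ge2m|\Omega|/K$ such that $M_i\le|Q|<2M_i$ whenever $Q\in\mathcal P_i$ meets $\Omega_1$. There are at most $|\Omega|/M_i$ such sets $Q$. As long as some $Q\in\mathcal P_i$ contains a positive number, but fewer than $M_i/K$, of the remaining elements of $\Omega_1$, delete those elements. Each $Q$ is used at most once, so at most $m|\Omega|/K$ elements are deleted.
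\end{proof}

\subsection{Cells and the branching function}\label{s:cells}
Let $\D:=\{(x,y,z)\in[0,1]^3:z\le x+y\}$, ordered coordinatewise. For $\bt=(x,y,z)\in\D$, the \emph{$\bt$-cells} (at scale $\delta$) are the level sets in $[0,1]^3$ of the map
\[ Q_\bt(p,\theta):=\big([p_2]_x,\ [\theta]_y,\ [\pi_{[\theta]_y}(p)]_z\big). \]
Call $(p,\theta)$ and $(p',\theta')$ \emph{$\bt$-close} if
\[ |p_2-p_2'|\lesssim\delta^x,\qquad|\theta-\theta'|\lesssim\delta^y,\qquad|\pi_\theta(p-p')|\lesssim\delta^z, \]
with absolute constants which may change from one use to the next. Since $z\le x+y$, the number $\theta$ in the last condition can be replaced by any number within $O(\delta^y)$ of it. It follows that closeness is symmetric and transitive up to constants, that the elements of a $\bt$-cell are $\bt$-close to each other, and that the pairs $\bt$-close to a given one are covered by $O(1)$ $\bt$-cells. For $\bt\le\bt'$ in $\D$ and a $\bt$-cell $Q$, we deduce:
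\begin{enumerate}
\item[(Q1)] The union of the $\bt'$-cells meeting $Q$ is covered by $O(1)$ $\bt$-cells.
\item[(Q2)] The number of these $\bt'$-cells is $\lesssim\delta^{-\|\bt'-\bt\|_1}$.
\end{enumerate}
For (Q2), count the possible values of the three coordinates of $Q_{\bt'}$ in turn.

Now let $\Omega$ be a sequence of configurations. Enumerate the rational points of $\D$, and apply Lemma \ref{l:unif} to the partitions of $\Omega$ into $\bt$-cells, for the first $\lfloor\sqrt n\rfloor$ values of $\bt$. Then $K\approx1$. Along a subsequence, we obtain sets $\Omega'\subset\Omega$ with $|\Omega'|\approx|\Omega|$, and numbers $f(\bt)$, such that for each rational $\bt\in\D$,
\begin{equation}\label{e:unif}
|\Omega'\cap Q|\approx|\Omega\cap Q|\approx\delta^{f(\bt)}|\Omega|\qquad\text{uniformly over the $\bt$-cells $Q$ meeting }\Omega'.
\end{equation}
So $\Omega'$ meets $\approx\delta^{-f(\bt)}$ of the $\bt$-cells, and $f(0,0,0)=0$. By (Q1) and (Q2), $f$ is non-decreasing and $1$-Lipschitz for the norm $\|\cdot\|_1$ (compare two points with their coordinatewise maximum). We extend $f$ continuously to $\D$, and call it the \emph{branching function}. By (Q1) and \eqref{e:unif}, if $\bt\le\bt'$ are rational and $Q$ is a $\bt$-cell, then
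\begin{equation}\label{e:count}
\Omega'\cap Q\text{ meets }\lessapprox\delta^{f(\bt)-f(\bt')}\text{ of the $\bt'$-cells.}
\end{equation}
We associate two profiles to $f$:
\begin{equation}\label{e:wc}
\bw(x):=\tfrac{d}{dx}f(x,1,1)\qquad\text{and}\qquad\bc(y):=\tfrac{d}{dy}f(1,y,1).
\end{equation}

\subsection{Entropy}
Let $H(\cdot)$ and $H(\cdot\mid\cdot)$ denote Shannon entropy and conditional entropy. Besides the chain rule, we use two facts. First, if $U$ takes at most $N$ values, each with probability at most $q$, then $\log(1/q)\le H(U)\le\log N$. Second, if $V'$ determines $V$ up to $K$ possibilities, then
\begin{equation}\label{e:cond}
H(U\mid V')\le H(U\mid V)+\log K.
\end{equation}
Along a sequence, we write $\HH:=\lim H/n$.

Let $((X,Y),\Theta)$ be a uniformly distributed element of $\Omega'$, and regard $Q_\bt$ as a random variable. By \eqref{e:unif}, $\HH(Q_\bt)=f(\bt)$ for rational $\bt$.

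\begin{lemma}[Submodularity]\label{l:sub}
For fixed $x\le x'$, the difference $f(x',y,z)-f(x,y,z)$ is a non-increasing function of $(y,z)$. For fixed $y\le y'$, the difference $f(x,y',z)-f(x,y,z)$ is a non-increasing function of $(x,z)$. In both statements, $(x,y,z)$ is restricted to $\D$.
\end{lemma}

\begin{proof}
By continuity, we may take all parameters rational. Write $\bt=(x,y,z)$. The variables $Q_{(x',y,z)}$ and $(Q_\bt,[Y]_{x'})$ determine each other. The variables $Q_{(x,y',z)}$ and $(Q_\bt,[\Theta]_{y'})$ determine each other up to $O(1)$ possibilities. So the two differences equal $\HH([Y]_{x'}\mid Q_\bt)$ and $\HH([\Theta]_{y'}\mid Q_\bt)$. Now apply (Q1) and \eqref{e:cond}.
\end{proof}

\section{Proof of the incidence bound}\label{s:inc}

\subsection{Configurations with linear branching}
We first put Theorem \ref{t:OS} in a form which does not refer to a product. For a configuration $\Gamma$, write $P_\theta:=\{p:(p,\theta)\in\Gamma\}$ and $P:=P(\Gamma)$.

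\begin{lemma}\label{l:linear}
Let $\beta,\gamma\in(0,1]$ and $0\le\alpha<\min\{1,\beta+\gamma\}$. There is $\eta>0$ such that, for small $\Delta\in2^{-\N}$, no configuration $\Gamma$ at scale $\Delta$ has all of the following properties.
\begin{enumerate}
\item The sets $B:=\{p_2:p\in P\}$ and $C:=\{\theta:P_\theta\ne\emptyset\}$ satisfy
\[ |B\cap I|\le\Delta^{-\eta}(r/\Delta)^\beta\qquad\text{and}\qquad|C\cap I|\le\Delta^{-\eta}(r/\Delta)^\gamma \]
for all intervals $I$ of length $r\ge\Delta$.
\item $|P|\le\Delta^{-\alpha-\beta-\eta}$, and $|\pi_\theta(P_\theta)|_\Delta\le\Delta^{-\alpha-\eta}$ for all $\theta\in C$.
\item $|\Gamma|\ge\Delta^{-\alpha-\beta-\gamma+\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ exists. In this proof, $U\preceq V$ means $U\le\Delta^{-K\eta}V$ for small $\Delta$, where $K$ depends only on $\gamma$. By the Cauchy--Schwarz inequality,
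\[ \sum_{\theta,\theta'\in C}|P_\theta\cap P_{\theta'}|\ge|\Gamma|^2/|P|\succeq\Delta^{-\alpha-\beta-2\gamma}. \]
Each term is $\preceq\Delta^{-\alpha-\beta}$, and $|C|\preceq\Delta^{-\gamma}$. Hence there are $\theta_0\in C$ and $C_1\subset C$ with $|C_1|\succeq\Delta^{-\gamma}$ such that $|P_\theta\cap P_{\theta_0}|\succeq\Delta^{-\alpha-\beta}$ for all $\theta\in C_1$. By (1), at least half of the points $\theta\in C_1$ satisfy $|\theta-\theta_0|\succeq1$. By the pigeonhole principle, there is $\rho=\pm2^{-j}$, with $j\ge0$ and $|\rho|\succeq1$, such that
\[ \bar C:=\rho^{-1}(C_1-\theta_0)\cap[1,2]\subset\Delta\Z \]
has $\succeq\Delta^{-\gamma}$ elements.

Define $\Lambda\colon[0,1]^2\to[0,1]^2$ by $\Lambda(p):=\frac12(\pi_{\theta_0}(p),1+\rho p_2)$. Then
\begin{equation}\label{e:Lambda}
\pi_c(\Lambda(p))=\tfrac12\big(\pi_{\theta_0+\rho c}(p)+c\big).
\end{equation}
Let $\bar\Lambda$ be $\Lambda$ followed by rounding down to $\Delta\Z^2$. Each value of $\bar\Lambda$ has $\preceq1$ preimages in $\Delta\Z^2$. Let $\bar A,\bar B$ be the two coordinate projections of $\bar\Lambda(P_{\theta_0})$, and let
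\[ G_c:=\bar\Lambda(P_{\theta_0+\rho c}\cap P_{\theta_0})\subset\bar A\times\bar B,\qquad c\in\bar C. \]
By (1) and (2), $|\bar A|\preceq\Delta^{-\alpha}$ and $|\bar B|\preceq\Delta^{-\beta}$, whereas $|G_c|\succeq\Delta^{-\alpha-\beta}$. Therefore
\[ |\bar A|\succeq\Delta^{-\alpha},\qquad|\bar B|\succeq\Delta^{-\beta},\qquad|G_c|\succeq|\bar A||\bar B|. \]
Now (1) shows that $\bar B$ and $\bar C$ are Frostman, with exponents $\beta$ and $\gamma$ and constants $\preceq1$. Finally, \eqref{e:Lambda} and (2) give $|\pi_c(G_c)|_\Delta\preceq\Delta^{-\alpha}\preceq|\bar A|$ for all $c\in\bar C$. For small $\eta$, this contradicts Theorem \ref{t:OS} with parameters $\alpha',\beta,\gamma$, where $\alpha<\alpha'<\min\{1,\beta+\gamma\}$.
\end{proof}

\subsection{Differentiability on the boundary}
Let $f$ be a branching function. Rescaling is only possible at points of the plane $z=x+y$. This plane is a null set, so Rademacher's theorem alone is not enough.

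\begin{lemma}\label{l:diff}
For a.e.\ $(x,y)\in\T$, the function $f\colon\D\to\R$ is differentiable at $(x,y,x+y)$.
\end{lemma}

\begin{proof}
For a.e.\ $x\in(0,1)$, the derivative $d(y',z'):=\partial_xf(x,y',z')$ exists for all rational $(y',z')\in[0,1]^2$ with $z'<x+y'$. Fix such an $x$. By Lemma \ref{l:sub}, $d$ is non-increasing. For $0<y<1-x$, define
\begin{align*}
v_-(y)&:=\sup\{d(y',z'):y'>y,\ z'>x+y\},\\
v_+(y)&:=\inf\{d(y',z'):y'<y,\ z'<x+y\}.
\end{align*}
Both sets are non-empty, and $v_-\le v_+$. If $y_1<y_2$, choose rationals $y'\in(y_1,y_2)$ and $z'\in(x+y_1,x+y')$. Then $v_+(y_2)\le d(y',z')\le v_-(y_1)$. The open intervals $(v_-(y),v_+(y))$ are therefore disjoint, and all but countably many of them are empty.

By the theorems of Fubini and Rademacher, it suffices to treat the points $(x,y)$ at which $v_-(y)=v_+(y)=:v$ and the function $(s,t)\mapsto f(s,t,s+t)$ is differentiable. Given $\epsilon>0$, choose pairs $(y_1,z_1)$ and $(y_2,z_2)$ as in the definitions of $v_+(y)$ and $v_-(y)$, respectively, with $|d(y_i,z_i)-v|<\epsilon$. Let $(x',y',z')\in\D$ be at a small distance $h$ from $(x,y,x+y)$, and put $x'':=z'-y'\le x'$. By Lemma \ref{l:sub}, the difference $f(x',y',z')-f(x'',y',z')$ lies between the two numbers
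\[ f(x',y_i,z_i)-f(x'',y_i,z_i)=d(y_i,z_i)(x'-x'')+o(h),\qquad i=1,2. \]
Since $\epsilon$ is arbitrary,
\[ f(x',y',z')=f(x'',y',x''+y')+v\cdot(x'-x'')+o(h). \]
The right side is an affine function of $(x',y',z')$ up to an error $o(h)$.
\end{proof}

\subsection{The local inequality}
Write $u(x,y):=\partial_zf(x,y,x+y)$, and recall \eqref{e:wc}.

\begin{proposition}\label{p:local}
For a.e.\ $(x,y)\in\T$, we have $u(x,y)\ge\bw(x)\odot\bc(y)$.
\end{proposition}

\begin{proof}
Fix $(x,y)$ such that the derivatives \eqref{e:wc} exist and $f$ is differentiable at $(x,y,x+y)$. Denote the gradient by $\nabla=(\beta,\gamma,\alpha)\in[0,1]^3$. Lemma \ref{l:sub} gives $\beta\ge\bw(x)$ and $\gamma\ge\bc(y)$, so it suffices to show that $\alpha\ge\beta\odot\gamma$. Suppose not. Then Lemma \ref{l:linear} applies, and gives a number $\eta>0$. Fix an integer $m\ge5/\eta$.

By differentiability and the Lipschitz property, there are a rational $\tau>0$ and a rational point $\bt=(x_0,y_0,x_0+y_0)$ such that $\bt+\tau\D\subset\D$ and
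\begin{equation}\label{e:lin}
|f(\bt+\tau\bh)-f(\bt)-\tau\nabla\cdot\bh|\le\tau/m,\qquad\bh\in\D.
\end{equation}
Take a $\bt$-cell $Q$ which meets $\Omega'$, and let $(\bar p,\bar\theta,\bar s)$ be the value of $Q_\bt$ on it. Map $Q$ into $[0,1)^3$ by $(p,\theta)\mapsto(q,\vartheta)$, where
\[ q_1:=\frac{\pi_{\bar\theta}(p)-\bar s}{r_{x_0}r_{y_0}},\qquad q_2:=\frac{p_2-\bar p}{r_{x_0}},\qquad\vartheta:=\frac{\theta-\bar\theta}{r_{y_0}}. \]
Then round down to $\Delta\Z^3$, where $\Delta:=r_\tau$. Let $\Gamma$ be the image of $\Omega'\cap Q$. Before rounding, we have the identity
\[ \pi_\vartheta(q-q')=\pi_\theta(p-p')/(r_{x_0}r_{y_0}). \]
Hence two elements of $Q$ are $(\bt+\tau\bh)$-close at scale $\delta$ if and only if their images are $\bh$-close at scale $\Delta$.

By \eqref{e:unif} and \eqref{e:lin}, it follows that $|\Gamma|\gtrapprox\Delta^{-\alpha-\beta-\gamma+2/m}$. By \eqref{e:count} and \eqref{e:lin}, if $\bh\le\bh'$ are rational, then the part of $\Gamma$ in any $\bh$-cell meets
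\[ \lessapprox\Delta^{-\nabla\cdot(\bh'-\bh)-2/m} \]
of the $\bh'$-cells at scale $\Delta$. We use this with the following pairs, where $0\le j\le m$.
\begin{center}
\begin{tabular}{ccl}
$\bh$&$\bh'$&quantity bounded\\ \hline
$(j/m,0,0)$&$(1,0,0)$&$|B\cap I|$ for intervals $I$ of length $\Delta^{j/m}$\\
$(0,j/m,0)$&$(0,1,0)$&$|C\cap I|$ for intervals $I$ of length $\Delta^{j/m}$\\
$(0,0,0)$&$(1,0,1)$&$|P|$\\
$(0,1,0)$&$(0,1,1)$&$|\pi_\vartheta(P_\vartheta)|_\Delta$
\end{tabular}
\end{center}
Intervals of other lengths cost a further factor $\Delta^{-1/m}$. So $\Gamma$ has properties (1)--(3) of Lemma \ref{l:linear} once $\delta$ is small, which is a contradiction.
\end{proof}

\subsection{Summing over scales}
The best splitting $z=x+y$ in Proposition \ref{p:local} may vary irregularly with $z$, so we cannot just integrate along a path in $\D$. The next proof uses submodularity to pay for all the jumps at once.

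\begin{proposition}\label{p:sum}
$f(0,1,1)\ge\int\bc+\int\bw\oplus\bc$.
\end{proposition}

\begin{proof}
Fix $N\in\N$, and write $F(i,j,k):=f(i/N,j/N,k/N)$. Whenever the right sides make sense, define
\begin{align*}
U_{i,j}&:=F(i,j,i+j)-F(i,j,i+j-1),\\
V_{i,j}&:=F(i+1,j,i+j)-F(i,j,i+j),\\
D_{i,j}&:=F(i,j+1,i+j)-F(i,j,i+j).
\end{align*}
For $i+j<N$, the two sums $V_{i,j}+U_{i+1,j}+D_{i+1,j}$ and $D_{i,j}+U_{i,j+1}+V_{i,j+1}$ both equal $F(i+1,j+1,i+j+1)-F(i,j,i+j)$. By Lemma \ref{l:sub}, $V_{i,j+1}\le V_{i,j}$ and $D_{i+1,j}\le D_{i,j}$. Hence
\[ U_{i+1,j}-U_{i,j+1}\le D_{i,j}-D_{i+1,j}, \]
and the right side is non-negative. Moving along the line $i+j=k$ from $(0,k)$, we obtain
\[ \max_{i+j=k}U_{i,j}\le U_{0,k}+\sum_{i+j=k-1}(D_{i,j}-D_{i+1,j}),\qquad1\le k\le N. \]
Sum over $k$. For each $j$, the sum over $i$ telescopes, so
\begin{equation}\label{e:sum}
\sum_{k=1}^N\max_{i+j=k}U_{i,j}\le\sum_{k=1}^NU_{0,k}+\sum_{j=0}^{N-1}D_{0,j}-\sum_{j=0}^{N-1}D_{N-j,j}\le f(0,1,1)-\int\bc.
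\end{equation}
In the last step, the first two sums add up to $f(0,1,1)$, and Lemma \ref{l:sub} gives $D_{N-j,j}\ge F(N,j+1,N)-F(N,j,N)$.

The left side of \eqref{e:sum} is the integral of $M_N(z):=N\max_{i+j=\lceil Nz\rceil}U_{i,j}\ge0$. If $f$ is differentiable at $(x,z-x,z)$, then $NU_{i,j}\to u(x,z-x)$ for $i=\lfloor Nx\rfloor$ and $j=\lceil Nz\rceil-i$. By Lemma \ref{l:diff} and Proposition \ref{p:local}, $\liminf_NM_N\ge\bw\oplus\bc$ almost everywhere. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{e:inc}]
If the claim fails, there is a sequence of $(\bw,\bc,o(1))$-uniform configurations violating \eqref{e:inc} with a fixed $\epsilon$. Let $f$ be its branching function. Within $\Omega$, an $(x,1,1)$-cell consists of the pairs with a given tube and a given value of $[p_2]_x$. These pairs have distinct values of $p_2$. A $(1,y,1)$-cell consists of the pairs with a given point and a given value of $[\theta]_y$. So \eqref{e:unif} shows that the profiles in \eqref{e:wc} are the given ones. By Proposition \ref{p:sum},
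\[ |\mathcal T(\Omega)|\gtrapprox\delta^{-f(0,1,1)}\ge\delta^{-\int\bc-\int\bw\oplus\bc}. \]
Since $|P(\Omega)|\delta^{-\int\bc}\approx|\Omega|\approx|\mathcal T(\Omega)|\delta^{-\int\bw}$, both bounds in \eqref{e:inc} hold for small $\delta$. This is a contradiction.
\end{proof}

\section{Sets with prescribed profiles}\label{s:examples}

\subsection{A construction with digits}

\begin{lemma}\label{l:digits}
Let $\ba,\bb,\bc$ be profiles with $\ba\ge\bb\oplus\bc$, and let $\eta>0$. For arbitrarily small $\delta$, there are $(\ba,\eta)$-, $(\bb,\eta)$- and $(\bc,\eta)$-uniform $\delta$-sets $A,B,C\subset[0,1)$ such that
\[ |A+BC|_\delta\le\delta^{-\eta}|A|. \]
Suppose in addition that $\sigma\in[0,1)$, that $\bc=0$ a.e.\ on $[0,\sigma]$, and that $\ba\ge\bb(\cdot-\sigma)$ on $[0,1]$. Then we can also arrange that
\[ C\subset[0,\rho)\qquad\text{and}\qquad|A+A+B(\rho+C)|_\delta\le\delta^{-\eta}|A| \]
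for a power of two $\rho\in[\delta^\sigma,\delta^{\sigma-\eta}]$ with $\rho\le1$.
\end{lemma}

\begin{proof}
For $N\in\N$ and $0\le k<N$, let $J_k:=[k/N,(k+1)/N)$. Let $b_k$ be the largest number such that $\bb\ge b_k$ on at least nine tenths of $J_k$, and define $c_k$ in the same way. Let $a_k$ be the smallest number such that $\ba\le a_k$ on at least nine tenths of $J_k$. As $N\to\infty$, the three resulting step functions converge to the profiles at all Lebesgue points. Fix $N>4/\eta$ so large that the $L^1$-errors are below $\eta/4$. For the second statement, we also require the fractional part of $\sigma N$ to be at most $\frac12$, which holds for infinitely many $N$.

We claim that
\begin{equation}\label{e:digits}
a_k\ge b_i\odot c_j\qquad\text{if }k\in\{i+j,i+j+1\}\text{ and }k<N.
\end{equation}
Indeed, the points with $x+y\in J_k$ fill half of the square $J_i\times J_j$. Among them, each of the inequalities $\bb(x)\ge b_i$, $\bc(y)\ge c_j$ and $\ba(x+y)\le a_k$ fails on at most a tenth of the area of the square. So all three hold on a set of positive measure, and \eqref{e:fubini} gives \eqref{e:digits}.

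Let $M$ be a large power of $2$, and let $\delta:=M^{-N}$. Put
\[ A:=\Big\{\sum_{k=0}^{N-1}d_kM^{-k-1}:d_k\in\Z,\ 0\le d_k<M^{a_k}\Big\}, \]
and define $B,C$ likewise with $b_k,c_k$. A dyadic interval of length $M^{-k}$ which meets $A$ contains $\prod_{i\ge k}\lceil M^{a_i}\rceil$ points of $A$. Hence $A$ is $(\ba,\eta)$-uniform for large $M$. The same argument applies to $B$ and $C$.

An element of $BC$ is a sum of $N^2$ terms $dd'M^{-i-j-2}$, with $0\le d<M^{b_i}$ and $0\le d'<M^{c_j}$. If $dd'\ne0$, then $b_i,c_j>0$, and both base-$M$ digits of $dd'$ are smaller than $M^{b_i\odot c_j}$. These digits occupy the positions $k=i+j$ and $k=i+j+1$. By \eqref{e:digits}, each term lies in $A+[0,\delta)$. The $m$-fold sum $A+\dots+A$ has at most $m^N|A|$ elements, so $|A+BC|_\delta\lesssim_N|A|$.

For the second statement, let $l:=\lfloor\sigma N\rfloor$ and $\rho:=M^{-l}$. Since $c_j=0$ for $j<l$, we have $C\subset[0,\rho)$. If $i+l<N$, then $J_i+\sigma$ covers at least half of $J_{i+l}$, and so $a_{i+l}\ge b_i$. Thus $\rho B\subset A+[0,\delta)$, and $|A+A+B(\rho+C)|_\delta\lesssim_N|A|$.
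\end{proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}\textup{(ii)}]
Apply Lemma \ref{l:digits} with $\eta/2$, and let $C^*$ be the set $(\rho+C)/2$, rounded down to $\delta\Z$. The rounding is at most two-to-one. So $C^*\subset[\rho/2,\rho)$ is $(\bc,\eta)$-uniform, and $A,B,C^*$ is $\eta$-admissible, for small $\delta$. The set $A+BC^*$ lies within $\delta$ of $\frac12(A+A+B(\rho+C))$, which gives the required bound.
\end{proof}

\begin{proof}[Proof of the converse statement in Theorem \ref{t:inc}]
Apply Lemma \ref{l:digits} with $\bb=\bw$ and $\ba=\bw\oplus\bc$, and with errors tending to zero. This gives a sequence $\Omega:=(A\times B)\times C$ with $|P(\Omega)|=|A||B|$ and $|\mathcal T(\Omega)|\lessapprox|A||C|$. These are the desired upper bounds, and they pass to the subsets $\Omega'$ from Section \ref{s:cells}. It remains to see that $\Omega'$ is $(\bw,\bc,o(1))$-uniform.

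Let $x,y$ be rational. Each $(x,1,1)$-cell contains $\lessapprox\delta^{-\int_x^1\bw}$ elements of $\Omega$. The number of these cells which meet $\Omega$ is
\[ \lessapprox|A||C|\delta^{-\int_0^x\bw}\approx|\Omega|\delta^{\int_x^1\bw}. \]
By \eqref{e:unif}, each $(x,1,1)$-cell meeting $\Omega'$ therefore contains $\approx\delta^{-\int_x^1\bw}$ elements of $\Omega'$. Also by \eqref{e:unif}, each $(1,y,1)$-cell meeting $\Omega'$ contains $\approx\delta^{-\int_y^1\bc}$ elements of $\Omega'$. Since dyadic intervals are nested, both estimates then hold uniformly for all $x,y\in[0,1]$.
\end{proof}

\subsection{An inequality of Mann type}
The estimate \eqref{e:mann} below is an analogue for profiles of Mann's theorem \cite{Ma} on the density of sumsets. We deduce it from Lemma \ref{l:digits} and Theorem \ref{t:OS}. The use of convex minorants follows the usual decomposition of branching functions into superlinear pieces, as in \cite{OS,OSmild}.

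\begin{lemma}\label{l:mann}
Let $\bw,\bc$ be profiles and $\gamma>0$, and assume that $\int_0^y\bc\ge\gamma y$ for all $y\in[0,1]$. Let $\widehat W$ be the greatest convex minorant of $W(x):=\int_0^x\bw$ on $[0,1]$, and let $\omega:=\widehat W'$. If $\widehat W(x_0)=W(x_0)$ and $\omega>0$ on $(x_0,1)$, then
\[ \int_{x_0}^1\bw\oplus\bc\ge\int_{x_0}^1\min\{1,\omega+\gamma\}. \]
\end{lemma}

\begin{proof}
We first show that if $\beta>0$, $[t,t+\ell]\subset[0,1]$, and $W(t+h)-W(t)\ge\beta h$ for $0\le h\le\ell$, then
\begin{equation}\label{e:mann}
\int_t^{t+\ell}\bw\oplus\bc\ge\ell\min\{1,\beta+\gamma\}.
\end{equation}
By passing to the profiles $\bw(t+\ell\,\cdot)$ and $\bc(\ell\,\cdot)$, we may assume that $[t,t+\ell]=[0,1]$. Put $\ba:=\bw\oplus\bc$. The set $\{\bc>0\}$ fills at least a proportion $\gamma$ of every interval $[0,y]$. Hence $\ba(z)\ge\bw(z)$ at every Lebesgue point $z\in(0,1)$ of $\bw$. We may therefore apply Lemma \ref{l:digits} with $\bb=\bw$, $\sigma=0$, and any $\eta>0$. Then $\rho=1$, $|A|\le\delta^{-\eta-\int\ba}$, and $|A+B(1+C)|_\delta\lesssim\delta^{-\eta}|A|$. The sets $B$ and $1+C$ are Frostman, with exponents $\beta$ and $\gamma$ and constants $O(\delta^{-2\eta})$. If $\int\ba<\min\{1,\beta+\gamma\}$, this contradicts Theorem \ref{t:OS} for small $\eta$. So \eqref{e:mann} holds.

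Let $(t,t+\ell)\subset(x_0,1)$ be a component of the open set $\{W>\widehat W\}$. On this interval $\omega$ is constant, and \eqref{e:mann} applies with $\beta=\omega$. Next, let $t\in(x_0,1)$ be a point where $W(t)=\widehat W(t)$, where $\omega(t)$ exists, and which is a Lebesgue point of $\bw\oplus\bc$. By convexity, $W(t+h)-W(t)\ge\omega(t)h$ for $h\ge0$. Letting $\ell\to0$ in \eqref{e:mann} gives $(\bw\oplus\bc)(t)\ge\min\{1,\omega(t)+\gamma\}$. These two cases cover almost all of $(x_0,1)$.
\end{proof}

\section{Proofs of the sum-product estimates}\label{s:products}

\subsection{Profiles of projections and fibres}

\begin{proposition}\label{p:product}
Let $\sigma\in[0,1)$ and $\epsilon\in\R$. Consider a sequence of $\delta$-sets $A,B,C$, and of sets $G_\theta\subset A\times B$, such that uniformly for $\theta\in C$,
\[ \theta\approx\delta^\sigma,\qquad|G_\theta|\gtrapprox|A||B|,\qquad|\pi_\theta(G_\theta)|_\delta\lessapprox\delta^{-\epsilon}|A|. \]
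After passing to a subsequence, there are profiles $\ba,\bb,\bc,\bs,\bw$ with the following properties.
\begin{enumerate}
\item For each $x\in[0,1]$, with $I$ ranging over the dyadic intervals of length $r_x$,
\[ |A|/\max_I|A\cap I|\lessapprox\delta^{-\int_0^x\ba}\lessapprox|A|_{r_x}. \]
The same holds for $(B,\bb)$ and $(C,\bc)$.
\item $\bw\le\bb$ and $\bs\ge\max\{\ba,\ \bb(\cdot-\sigma),\ \bw\oplus\bc\}$ on $[0,1]$.
\item $\int(\bs-\ba)=\int(\bb-\bw)\le\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega:=\{(p,\theta):\theta\in C,\ p\in G_\theta\}$. Let $\Omega',f,\bw,\bc$ and $X,Y,\Theta$ be as in Section \ref{s:prelim}, and put $S:=X+\Theta Y$. The normalised entropies below are Lipschitz in the scale parameters up to errors $O(1/n)$, so we may assume that all the limits exist. Since $|\Omega'|\approx|A||B||C|$, we have
\[ \HH(X,Y,\Theta)=\HH(X)+\HH(Y)+\HH(\Theta). \]
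So the mutual information between any one of $X,Y,\Theta$ and the other two is $o(n)$. By the data processing inequality, the value of $\HH$ on a function of one of them does not change when we condition on the other two. In particular,
\begin{equation}\label{e:indep}
\int_0^y\bc=f(1,y,1)-f(1,0,1)=\HH([\Theta]_y\mid X,Y)=\HH([\Theta]_y)=f(0,y,0).
\end{equation}
Define the profiles $\ba,\bb,\bs$ by
\begin{gather*}
\int_0^x\ba=\HH([X]_x),\qquad\int_0^x\bb=\HH([Y]_x)=f(x,0,0),\\
\int_0^z\bs=\HH([S]_z\mid\Theta)=f(0,1,z)-f(0,1,0).
\end{gather*}
Property (1) follows because $\mathbb P(X\in I)\lessapprox|A\cap I|/|A|$, and likewise for $Y$ and $\Theta$. In particular $|A|\approx\delta^{-\int\ba}$, so the bound on $|\pi_\theta(G_\theta)|_\delta$ gives $\int\bs\le\int\ba+\epsilon$. Moreover,
\[ \int\bs+\int\bw=f(1,1,1)-f(0,1,0)=\int\ba+\int\bb. \]
This proves (3).

The inequality $\bw\le\bb$ is contained in Lemma \ref{l:sub}. For $z<z'$, we have
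\[ \int_z^{z'}\bs=\HH([S]_{z'}\mid[S]_z,\Theta)\ge\HH([S]_{z'}\mid[S]_z,\Theta,Y)=\HH([S]_{z'}\mid\Theta,Y)-\HH([S]_z\mid\Theta,Y). \]
Given $\Theta$ and $Y$, the variables $[S]_z$ and $[X]_z$ determine each other up to two possibilities. So $\HH([S]_z\mid\Theta,Y)=\int_0^z\ba$, and $\bs\ge\ba$. Given $\Theta$ and $X$, the variables $[S]_z$ and $[Y]_{z-\sigma}$ determine each other up to $\approx1$ possibilities, for $z\ge\sigma$. So the same argument gives $\bs\ge\bb(\cdot-\sigma)$.

By Lemma \ref{l:sub}, the difference $f(x,1,z)-f(x,y,z)$ lies between its values at $(x,z)=(1,1)$ and at $(x,z)=(0,0)$. These values agree by \eqref{e:indep}, so the difference does not depend on $(x,z)$. Consequently, for $z=x+y$ and $0<h<z$,
\[ f(x,y,z)-f(x,y,z-h)=f(x,1,z)-f(x,1,z-h)\le f(0,1,z)-f(0,1,z-h), \]
where the last step is Lemma \ref{l:sub} again. Thus $u(x,y)\le\bs(x+y)$ for a.e.\ $(x,y)\in\T$. Proposition \ref{p:local} and \eqref{e:fubini} now give $\bs\ge\bw\oplus\bc$.
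\end{proof}

\subsection{The criterion for expansion}

\begin{proof}[Proof of Theorem \ref{t:criterion}\textup{(i)}]
Suppose that no $\eta,\delta_0$ work. Then there is a sequence of $o(1)$-admissible triples to which Proposition \ref{p:product} applies with $\epsilon=0$. By (1), the profiles $\ba,\bb,\bc$ in the proposition are the given ones. By (2) and (3), $\bs=\ba$ and $\bw=\bb$. Now (2) says that \eqref{e:criterion} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sym}]
If the conclusion fails, the same argument gives profiles with $\ba\ge\bb\oplus\bc$ such that
\[ \int\ba\le\alpha,\quad\int\bb\ge\beta,\quad\int\bc\ge\gamma,\quad\int_0^x\bb\ge\kappa x,\quad\int_0^x\bc\ge\lambda x\qquad(0\le x\le1). \]
Apply Lemma \ref{l:mann} with $\bw=\bb$, with $x_0=0$, and with $\lambda$ in place of $\gamma$. Here $\kappa\le\omega\le1$. By the convexity of $t\mapsto(1-t-\lambda)_+$,
\[ 1-\alpha\le\int(1-\omega-\lambda)_+\le\frac{(1-\kappa-\lambda)_+}{1-\kappa}\int(1-\omega)\le(1-\kappa-\lambda)_+L. \]
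Since $\oplus$ is symmetric, the same bound holds with $L':=(1-\gamma)/(1-\lambda)$ in place of $L$. Hence $\alpha\ge\alpha_*$.

For sharpness, let $\bb=\kappa$ on $[0,L]$, $\bc=\lambda$ on $[0,L']$, and $\ba=\kappa\odot\lambda$ on $[0,\min\{L,L'\}]$. Let each profile equal $1$ on the rest of $[0,1]$. Then \eqref{e:criterion} holds with $\sigma=0$, and the integrals of $\ba,\bb,\bc$ are $\alpha_*,\beta,\gamma$. The examples constructed for Theorem \ref{t:criterion}(ii) have $C\subset[\frac12,1]$. If $\alpha>\alpha_*$, they disprove the statement, provided that we first increase $\beta$ and $\gamma$ slightly to absorb the errors.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}\textup{(i)}]
Suppose that the conclusion fails for a number $\epsilon$, along a sequence with $\delta,\eta\to0$. We must show that $\epsilon\ge\epsilon_*$.

The dyadic $\delta$-intervals of $\nu$-measure below $\delta^2$ have total measure $O(\delta)$. Among the others, we find a family of intervals with comparable measures, and with total measure $\gtrsim1/n$. The set $C\subset[\frac12,1]$ of their left endpoints is $(\delta,\gamma,\delta^{-o(1)})$-Frostman. Each $\theta\in C$ is within $\delta$ of $\spt\nu$, so there is $G_\theta\subset A\times B$ with $|G_\theta|\gtrapprox|A||B|$ and $|\pi_\theta(G_\theta)|_\delta\lesssim\delta^{-\epsilon}|A|$.

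Apply Proposition \ref{p:product} with $\sigma=0$. By (1),
\[ \int\ba\le\alpha,\quad\int\bb\ge\beta,\quad\int_0^x\bb\ge\kappa x,\quad\int_0^x\bc\ge\gamma x\qquad(0\le x\le1). \]
Put $g:=\int(\bs-\ba)=\int(\bb-\bw)\le\epsilon$. Since $\bs\ge\max\{\ba,\bb\}$, we have $g\ge\max\{0,\beta-\alpha\}$. It remains to compare $g$ with the third term in \eqref{e:eps}.

Let $W,\widehat W,\omega$ be as in Lemma \ref{l:mann}. As $\bw\le\bb$, we have $W(x)\ge\int_0^x\bb-g\ge\kappa x-g$, and so $\widehat W(x)\ge\kappa x-g$. Since $\omega$ is non-decreasing, it follows that
\begin{equation}\label{e:moments}
\int(\kappa-\omega)_+=\max_x\big(\kappa x-\widehat W(x)\big)\le g,\qquad\int(1-\omega)=1-W(1)\le1-\beta+g.
\end{equation}

Let $x_0$ be the largest point at which $W(x)-(\kappa-\gamma_0)x$ attains its minimum. Then $W(x_0)=\widehat W(x_0)$. Moreover, $\omega\le\kappa-\gamma_0$ on $(0,x_0)$, and $\omega>\kappa-\gamma_0\ge0$ on $(x_0,1)$. We use $\bs\ge\bb$ on the first interval. On the second, we use $\bs\ge\bw\oplus\bc$ and Lemma \ref{l:mann}. This gives
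\begin{equation}\label{e:deficit}
1-\alpha-g\le\int(1-\bs)\le(1-\kappa)x_0+\int_{x_0}^1(1-\omega-\gamma)_+.
\end{equation}

Define
\[ R(t):=\mu_1(1-t)+\mu_2(\kappa-t)_+,\qquad\mu_1:=1-\frac{\gamma_1}{1-\kappa},\qquad\mu_2:=\frac{\gamma_1}{\gamma_0}-\mu_1. \]
Clearly $0\le\mu_1\le1$. Also $\mu_2\ge0$, because either $\gamma_1=1-\kappa$ and $\mu_1=0$, or $\gamma_1=\gamma\ge\gamma_0$. So $R$ is non-increasing. It is affine on $[0,\kappa]$ and on $[\kappa,1]$, and
\[ R(\kappa-\gamma_0)=1-\kappa,\qquad R(\kappa)=(1-\kappa-\gamma)_+,\qquad R(1)=0. \]
Thus $R\ge1-\kappa$ on $[0,\kappa-\gamma_0]$. The convex function $(1-t-\gamma)_+$ is at most $R(t)$ at the three displayed points, and hence on all of $[\kappa-\gamma_0,1]$. So the right side of \eqref{e:deficit} is at most $\int R(\omega)$. By \eqref{e:moments},
\[ 1-\alpha-g\le\mu_1(1-\beta+g)+\mu_2g=1-\beta-\gamma_1L+\frac{\gamma_1}{\gamma_0}\,g. \]
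This rearranges to $g\ge\frac{\gamma_0}{\gamma_0+\gamma_1}(\gamma_1L-(\alpha-\beta))$. Hence $\epsilon\ge g\ge\epsilon_*$.
\end{proof}

\section{Sharpness of the exponent}\label{s:sharp}

We now prove Theorem \ref{main}(ii). The number $\epsilon_*$ depends continuously on the parameters. After decreasing $\alpha$ and increasing $\beta,\gamma,\kappa$ slightly where necessary, we may assume that they are all rational. We take $n$ large, and so divisible that all the powers of $\delta$ in the construction are integer powers of $2$. Write
\[ E(\Delta,s):=\Delta^s\Z\cap[0,1). \]
For $s\in[0,1]$, this is a $(\Delta,s,O(1))$-Frostman subset of $\Delta\Z$ with $\Delta^{-s}$ elements. The building block is the classical example of a grid projected in rational directions; compare \cite{KM} and \cite[Section 5]{OSmild}.

\begin{lemma}\label{l:grid}
Let $\Delta\in[\delta,1]$ be a fixed rational power of $\delta$. Let $s,t\ge0$ be rational, with $s+t=\gamma$, $s\le1-\kappa$ and $t\le\kappa$. There is a $(\delta,\gamma,O(n^2))$-Frostman measure $\nu$ on $[\frac12,1]$ such that
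\[ |E(\Delta,\kappa+s-t)+cE(\Delta,\kappa)|_\Delta\lesssim\Delta^{-\kappa-s},\qquad c\in\spt\nu. \]
\end{lemma}

\begin{proof}
Let $C\subset[\frac12,\frac{14}{15}]$ consist of the numbers $\Delta^{s-t}m/m'$, where
\[ m\in[10\Delta^{-s},14\Delta^{-s}]\qquad\text{and}\qquad m'\in[15\Delta^{-t},20\Delta^{-t}] \]
are distinct primes. These numbers are $\gtrsim\Delta^\gamma$-separated, and $|C|\gtrsim\Delta^{-\gamma}/n^2$ by the prime number theorem. (If $\Delta^s=1$ or $\Delta^t=1$, the relevant primes are $11,13$ or $17,19$.) For $c=\Delta^{s-t}m/m'$, the sumset in the statement lies in $(\Delta^{\kappa+s-t}/m')\Z\cap[0,2]$, so it has $\lesssim\Delta^{-\kappa-s}$ elements.

Let $\nu$ be the average of the uniform probability measures on the intervals $[c,c+\Delta/15]$, $c\in C$. The covering bound then holds on $\spt\nu$. Up to a factor $O(n^2)$, the measure $\nu(B(x,r))$ is at most $r$ if $\Delta^\gamma\le r\le1$, at most $\Delta^\gamma$ if $\Delta\le r\le\Delta^\gamma$, and at most $\Delta^{\gamma-1}r$ if $r\le\Delta$. Each of these bounds is at most $r^\gamma$.
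\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(ii)}]
Put $d:=(\alpha-\beta)/L$. Assume first that $-\gamma_0\le d\le\gamma_1$, and write $d=\tau\gamma_1-(1-\tau)\gamma_0$ with $\tau\in[0,1]$. Then $\epsilon_*=L(1-\tau)\gamma_0$, so
\begin{equation}\label{e:target}
\alpha+\epsilon_*=\beta+L\tau\gamma_1.
\end{equation}
Let $\Delta:=\delta^L$. We will find sets $A',B'\subset\Delta\Z\cap[0,1)$ and a $(\delta,\gamma,O(n^2))$-Frostman measure $\nu$ on $[\frac12,1]$, such that $B'$ is $(\Delta,\kappa,O(1))$-Frostman and
\begin{equation}\label{e:coarse}
|A'|=\Delta^{-\kappa-d},\qquad|B'|=\Delta^{-\kappa},\qquad|A'+cB'|_\Delta\lesssim\Delta^{-\kappa-\tau\gamma_1}\quad(c\in\spt\nu).
\end{equation}

If $\gamma_0=\gamma_1=\gamma$, this is Lemma \ref{l:grid} with $s=\tau\gamma$ and $t=(1-\tau)\gamma$. Otherwise, let $\Delta_0:=\Delta^{1-\tau}$ and $\Delta_1:=\Delta^\tau$, and define
\begin{gather*}
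A_0:=E(\Delta_0,\kappa-\gamma_0),\qquad A_1:=E(\Delta_1,\kappa+\gamma_1),\qquad B_i:=E(\Delta_i,\kappa),\\
A':=A_0+\Delta_0A_1,\qquad B':=B_0+\Delta_0B_1.
\end{gather*}
The cardinalities are as in \eqref{e:coarse}, and $B'$ is $(\Delta,\kappa,O(1))$-Frostman. We need to choose $\nu$ so that $|A'+cB'|_\Delta\lesssim\Delta_0^{-\kappa}\Delta_1^{-\kappa-\gamma_1}$. There are two cases.
\begin{itemize}
\item Suppose that $\gamma_1=\gamma$ and $\gamma_0=\kappa$. Then $A_0=\{0\}$, so $A'+cB'$ is a union of $\Delta_0^{-\kappa}$ translates of $\Delta_0(A_1+cB_1)$. Take $\nu$ from Lemma \ref{l:grid} at scale $\Delta_1$, with $(s,t)=(\gamma,0)$.
\item Suppose that $\gamma_1=1-\kappa$. Since $|A'+cB'|_\Delta\lesssim\Delta_1^{-1}|A_0+cB_0|_{\Delta_0}$, it suffices to have $|A_0+cB_0|_{\Delta_0}\lesssim\Delta_0^{-\kappa}$. If $\gamma_0=\gamma$, take $\nu$ from Lemma \ref{l:grid} at scale $\Delta_0$, with $(s,t)=(0,\gamma)$. If $\gamma_0=\kappa$, then $A_0=\{0\}$, and we take normalised Lebesgue measure on $[\frac12,1]$.
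\end{itemize}
This proves \eqref{e:coarse}.

Now let $J:=\delta\Z\cap[0,\Delta)$, $A:=A'+J$ and $B:=B'+J$. Since $L\kappa+1-L=\beta$, we have $|A|=\delta^{-\alpha}$ and $|B|=\delta^{-\beta}$. The set $B$ is $(\delta,\kappa,O(1))$-Frostman. So (A)--(C) hold for large $n$. For $c\in\spt\nu$, \eqref{e:coarse} and \eqref{e:target} give
\[ |A+cB|_\delta\lesssim(\Delta/\delta)|A'+cB'|_\Delta\lesssim\delta^{-\beta-L\tau\gamma_1}=\delta^{-\epsilon_*}|A|. \]

If $d>\gamma_1$, then $\epsilon_*=0$. The example with $\tau=1$ then has $|A|\le\delta^{-\alpha}$ and $|A+cB|_\delta\lesssim|A|$. If $d<-\gamma_0$, then $\epsilon_*=\beta-\alpha$. The example with $\tau=0$ then has $|A|\ge\delta^{-\alpha}$ and $|A+cB|_\delta\lesssim\delta^{-\beta}$, and we replace $A$ by a subset with $\delta^{-\alpha}$ elements.
\end{proof}

\begin{remark}
In \cite{O}, the Frostman conditions are imposed with constant $1$ for $r\le\delta^{\epsilon_0}$. Such conditions imply ours with $\eta=\epsilon_0$, so Theorem \ref{main}(i) applies to that formulation. The Frostman constants in the examples above are $O(n^2)$. If $\gamma<1$, then building the examples with slightly larger $\beta,\gamma,\kappa$ shows that $\epsilon_*$ is optimal in that formulation too.
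\end{remark}

\begin{thebibliography}{99}

\bibitem{Bo} J.~Bourgain. The discretized sum-product and projection theorems. \emph{J. Anal. Math.}, 112:193--236, 2010.

\bibitem{CPZ} A.~Cohen, C.~Pohoata, and D.~Zakharov. Lower bounds for incidences. arXiv:2409.07658.

\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang, and D.~Zakharov. Spread-out Furstenberg sets II: general configurations and fractal restricted projections. arXiv:2610.13682.

\bibitem{DW} C.~Demeter and H.~Wang. Szemer\'edi--Trotter bounds for tubes and applications. arXiv:2406.06884.

\bibitem{He} W.~He. Orthogonal projections of discretized sets. \emph{J. Fractal Geom.}, 7(3):271--317, 2020.

\bibitem{KM} R.~Kaufman and P.~Mattila. Hausdorff dimension and exceptional sets of linear transformations. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 1:387--392, 1975.

\bibitem{Ma} H.~B. Mann. A proof of the fundamental theorem on the density of sums of sets of positive integers. \emph{Ann. of Math. (2)}, 43:523--527, 1942.

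\bibitem{O} T.~Orponen. On the discretised $ABC$ sum-product problem. arXiv:2110.02779.

\bibitem{OKT} T.~Orponen. Asymmetric sum-product theorems for Katz--Tao sets. arXiv:2511.05091.

\bibitem{OS} T.~Orponen and P.~Shmerkin. Projections, Furstenberg sets, and the $ABC$ sum-product problem. \emph{J. Amer. Math. Soc.}, 39(3):857--913, 2026.

\bibitem{OSmild} T.~Orponen and P.~Shmerkin. Furstenberg-type estimates under mild non-concentration assumptions. arXiv:2603.19171.

\bibitem{RW} K.~Ren and H.~Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819.

\bibitem{ST} E.~Szemer\'edi and W.~T. Trotter, Jr. Extremal problems in discrete geometry. \emph{Combinatorica}, 3(3--4):381--392, 1983.

\bibitem{WW} H.~Wang and S.~Wu. Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities. arXiv:2411.08871.

\end{thebibliography}

\end{document}
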